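\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\wind}{\operatorname{wind}}
\newcommand{\ta}{\widetilde\alpha}
\newcommand{\tb}{\widetilde\beta}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\oC}{\overline C}

\begin{document}

\title{Surface braid groups as matrix groups over\\
polycyclic metabelian group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every braid group of a compact surface with boundary embeds in
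$\GL_N(\Z[G])$, where $G$ is a torsion-free polycyclic metabelian group. The same
holds for closed surfaces once a single central element of $\Z[G]$ is inverted. All of
these groups also embed in matrix groups over the skew field of fractions of a
nilpotent group of class two. The proofs rest on an extension to surfaces of higher
genus of the faithfulness theorem of Bigelow and Krammer.
\end{abstract}

\section{Introduction}

The Artin braid group $B_n$ acts on the homology of an Abelian covering of the space
of pairs of points in the $n$-punctured disc~\cite{Law}. Bigelow~\cite{Big} and
Krammer~\cite{Kra} showed that this action is faithful, and hence that $B_n$ is a
group of matrices over the group ring $\Z[\Z^2]$. It is natural to look for a similar
description of the braid group $B_n(\Sigma)$ of an arbitrary compact surface $\Sigma$.

In positive genus the construction does not carry over with Abelian coefficients. For
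orientable surfaces with boundary, An and Ko~\cite{AK} replaced $\Z^2$ by a group of
Heisenberg type, and obtained representations of $B_n(\Sigma)$ over its group ring.
They left open the question of faithfulness. Bellingeri, Godelle and
Guaschi~\cite{BGG} recovered this group from the quotient of a mixed surface braid
group by the third term $\Gamma_3$ of its lower central series, and proved that no
Abelian quotient can take its place. Related representations have been studied by
Blanchet, Palmer and Shaukat~\cite{BPS} and by Palmer and Souli\'e~\cite{PS}. In the
setting of mapping class groups, Detcherry and Martel~\cite{DM} reduced faithfulness
to the non-vanishing of a twisted intersection pairing, as in Bigelow's proof.

The purpose of this paper is to obtain faithful representations with metabelian
coefficients, for all compact surfaces and any number of strings.

\begin{thm}\label{thm:main}
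Let $\Sigma$ be a compact, connected surface, and let $n\geq 1$. There exist an
integer $N$ and a torsion-free polycyclic metabelian group $G$ for which the following
assertions hold.
\begin{enumerate}[(i)]
\item If $\Sigma$ has non-empty boundary, then $B_n(\Sigma)$ embeds in $\GL_N(\Z[G])$.
\item In all cases, $B_n(\Sigma)$ embeds in $\GL_N(\Z[G][\delta^{-1}])$, where
\[
\delta=(1-q)(1-t)(1-q^2t),
\]
and $q,t$ is a basis of a central subgroup $\Z^2$ of $G$.
\item In all cases, $B_n(\Sigma)$ embeds in $\GL_N(\cD)$, where $\cD$ is the skew
field of fractions of the rational group algebra of a finitely-generated torsion-free
nilpotent group of class two.
\end{enumerate}
\end{thm}

The main step is a faithfulness theorem for a homological representation. Suppose that
$\Sigma$ is closed and oriented, of genus $g\geq 2$, with fundamental group $\pi$. Let
$X$ be a set of $n$ points of $\Sigma$, and let $C$ be the space of ordered pairs of
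distinct points of $\Sigma\setminus X$. Forgetting the first two strings gives a short
exact sequence of pure braid groups:
\begin{equation}\label{eq:ses}
1\longrightarrow \pi_1(C)\longrightarrow P_{2+n}(\Sigma)\longrightarrow
P_n(\Sigma)\longrightarrow 1.
\end{equation}
In Section~\ref{sec:prelim} we define a homomorphism
\[
\Phi\colon P_{2+n}(\Sigma)\longrightarrow Q=\pi\times\pi\times H.
\]
Its first two components record the homotopy classes of the first two strings. The
third factors through $P_{2+n}(\Sigma)/\Gamma_3(P_{2+n}(\Sigma))$, and is the
counterpart of the coefficients of~\cite{AK,BGG}.

\begin{thm}\label{thm:hom}
Let $g\geq 2$ and $n\geq 4$. The action of $P_n(\Sigma)$ on $H_2(C;\Z[Q])$ determined
by~\eqref{eq:ses} and $\Phi$ is faithful.
\end{thm}

The strategy of the proof is Bigelow's: we show that an intersection pairing detects
essential intersections of arcs. His argument is planar, so we pass to the universal
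covering of $\Sigma$. There each of the two moving points winds around every translate
of the other, which produces terms that are absent for the disc. The new observation
is that if the lifts of the arcs are extremal for an ordering of $\pi$, then these
terms split as a sum of contributions from the two points separately
(Lemma~\ref{lem:translates}). To deduce Theorem~\ref{thm:main}, we embed $\Z[\pi]$ in
a ring of matrices over a tensor product of free algebras.

We do not decide whether $B_n(\Sigma)$ is linear over a commutative field, nor whether
the original representations of~\cite{AK} are faithful. Over $\C$ we obtain the
following approximation to linearity.

\begin{cor}\label{cor:balls}
Let $\Sigma$ be a compact, connected surface, and fix a finite generating set of
$B_n(\Sigma)$. There is a constant $\kappa$ such that for every $L\geq 2$, some
complex representation of $B_n(\Sigma)$ of dimension at most $L^\kappa$ is injective
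on the set of braids of length at most $L$.
\end{cor}

The paper is arranged as follows. Section~\ref{sec:prelim} introduces the coefficients
and the homology classes that we use. Section~\ref{sec:pairing} is devoted to the
intersection pairing and to the proof of Theorem~\ref{thm:hom}. In
Section~\ref{sec:rings} we construct the embedding of $\Z[\pi]$, and in
Section~\ref{sec:matrices} we prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:balls}.

\section{Configuration spaces and local coefficients}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:rings}, $\Sigma$ is a closed Riemann surface of
genus $g\geq 2$, and $n\geq 4$. Let $\FF_k(\Sigma)$ be the space of $k$-tuples of
distinct points of $\Sigma$, so that $P_k(\Sigma)=\pi_1(\FF_k(\Sigma))$. We write
$(y_1,y_2,x_1,\ldots,x_n)$ for a point of $\Sigma^{2+n}$. The map
$\FF_{2+n}(\Sigma)\to\FF_n(\Sigma)$ is a fibre bundle with fibre
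$C=\FF_2(\Sigma\setminus X)$, and gives rise to~\eqref{eq:ses}, see~\cite{FaN}. The
space $C$ is itself a bundle whose base and fibre are punctured surfaces. It is
therefore aspherical, and has the homotopy type of a finite $2$-complex.

\subsection{A nilpotent group of class two}

By a \emph{meridian} of a divisor we mean the positively-oriented boundary of a small
transverse disc, joined to the basepoint by any path.

\begin{prop}\label{prop:H}
There exist a finitely-generated torsion-free nilpotent group $H$ of class at most
two, a central subgroup $\Z^2$ of $H$ with basis $q,t$, and a homomorphism
$h\colon P_{2+n}(\Sigma)\to H$ that sends the meridians of each divisor $\{y_a=x_i\}$
to $q$, and those of $\{y_1=y_2\}$ to $t$.
\end{prop}

\begin{proof}
Choose a map from $\Sigma^{2+n}$ to the torus $\mathbb T=(S^1)^{2g(2+n)}$ that induces
an isomorphism on $H^1$. The integral cohomology ring of $\Sigma^{2+n}$ is generated
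in degree one, so this map is surjective on $H^2$. Hence the line bundles of the two
divisors $\sum_{a,i}\{y_a=x_i\}$ and $\{y_1=y_2\}$ are topologically the pull-backs of
two line bundles on $\mathbb T$.

Let $E\to\mathbb T$ be the corresponding principal $(\C^*)^2$-bundle, and set
$H=\pi_1(E)$. This is a central extension of $\pi_1(\mathbb T)$ by
$\pi_1((\C^*)^2)=\Z^2$, and we let $q,t$ be the standard basis of the latter group.
The sections that define the two divisors do not vanish on $\FF_{2+n}(\Sigma)$, so
they give a map $\FF_{2+n}(\Sigma)\to E$. Let $h$ be the induced homomorphism. On the
disc bounded by a meridian, one section has a simple zero and the other has no zero.
This gives the stated values.
\end{proof}

Let $Q=\pi\times\pi\times H$, and let $\Phi\colon P_{2+n}(\Sigma)\to Q$ be the
homomorphism whose components are induced by $y_1$, by $y_2$, and by $h$. We regard
$q$ and $t$ as central elements of $Q$, and we define $\delta$ as in
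Theorem~\ref{thm:main}.

We call a ring $R$ \emph{admissible} if it contains $\Z[Q]$ as a subring, $q$ and $t$
are central in $R$, and $\delta$ is a unit of $R$. Since $\Z[Q]$ is a free
$\Z[q^{\pm1},t^{\pm1}]$-module, the ring $\Z[Q][\delta^{-1}]$ is admissible. For any
ring $R$ containing $\Z[Q]$, left multiplication through $\Phi$ defines a local system
of right $R$-modules on $\FF_{2+n}(\Sigma)$. The monodromy of the bundle then gives an
$R$-linear action of $P_n(\Sigma)$ on $H_*(C;R)$.

\subsection{Homology with admissible coefficients}

Let $Y$ be the blow-up of $\Sigma\times\Sigma$ at the points $(x,x)$, $x\in X$. Then
$D=Y\setminus C$ is a divisor with normal crossings. Its components are the proper
transforms of the curves $\{y_a=x\}$, that of the diagonal, and the exceptional
curves. The images under $\Phi$ of their meridians are $q$, $t$ and $q^2t$
respectively. Let $\oC$ be the real oriented blow-up of $Y$ along the components of
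$D$. It is a compact manifold with corners whose interior is $C$, and there is a
projection $\varpi\colon\partial\oC\to D$. The next lemma is a standard vanishing
argument, compare~\cite{Koh}.

\begin{lem}\label{lem:vanish}
Let $R$ be admissible.
\begin{enumerate}[(i)]
\item For every open subset $O$ of $D$, the natural map
$H_*(C;R)\to H_*(\oC,\varpi^{-1}(O);R)$ is an isomorphism.
\item For some $k$, the module $H_2(C;R)\oplus R^k$ is free of finite rank.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The preimage of a small standard neighbourhood of a point of $D$ has the homotopy
type of $S^1$ or of $S^1\times S^1$. The monodromy along a circle factor is a central
element $m\in\{q,t,q^2t\}$, and $1-m$ is a unit. So this preimage has zero homology.
By Mayer--Vietoris, $H_*(\varpi^{-1}(O);R)=0$, and~(i) follows.

(ii) By~(i) with $O=D$ and Lefschetz duality, $H_i(C;R)\cong H^{4-i}(C;R)$, which
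vanishes for $i<2$. The cellular chains of a finite $2$-complex homotopy equivalent to
$C$ thus form an exact sequence
\[
0\to H_2(C;R)\to C_2\to C_1\to C_0\to 0
\]
in which the $C_i$ are free of finite rank. Hence
$H_2(C;R)\oplus C_1\cong C_2\oplus C_0$.
\end{proof}

In particular, $H_2(C;R)$ may be identified with the locally finite homology group
$H_2^{\mathrm{lf}}(C;R)=H_2(\oC,\partial\oC;R)$.

\subsection{Classes associated with arcs}

By an \emph{arc} we mean a smooth embedding of $[0,1]$ in $\Sigma$ that meets $X$
exactly in its two endpoints. These endpoints are thus distinct. For an arc $\alpha$,
set
\[
T_\alpha=\{(\alpha(s),\alpha(s')) : 0<s<s'<1\}\subset C.
\]
For an arc $\beta$, let $\beta_1$ and $\beta_2$ be nearby arcs with the same
endpoints, one on each side of $\beta$, and let $S_\beta\subset C$ be the product of
their interiors.

The surfaces $T_\alpha$ and $S_\beta$ are contractible and properly embedded. We
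orient them, and we lift them to the covering of $C$ with group $Q$ defined by $\Phi$.
Then $T_\alpha$ defines a class $[\alpha]\in H_2^{\mathrm{lf}}(C;R)=H_2(C;R)$, and
intersection with $S_\beta$ defines an $R$-linear map
$\iota_\beta\colon H_2(C;R)\to R$. Other orientations and lifts change these objects
by units of the form $\pm m$, where $m\in Q$.

Suppose that $\alpha$ and $\beta$ are transverse and have no common endpoint. We then
take $\beta_1$ and $\beta_2$ so close to $\beta$ that $\alpha$ meets the region
between them only in short transverse segments, one through each point of
$\alpha\cap\beta$. Each point $z\in T_\alpha\cap S_\beta$ has a sign $\epsilon(z)$,
and there is an element $m(z)\in Q$ that compares the two lifts over $z$.

\begin{lem}\label{lem:pairing}
In this situation,
$\iota_\beta([\alpha])=\sum_{z\in T_\alpha\cap S_\beta}\epsilon(z)\,m(z)$.
\end{lem}

\begin{proof}
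Let $O$ be the complement in $D$ of the closure of $S_\beta$. Intersection with
$S_\beta$ is defined on $H_2(\oC,\varpi^{-1}(O);R)$. The closure of $T_\alpha$ in
$\oC$ is a pentagon with boundary in $\partial\oC$. This boundary lies in
$\varpi^{-1}(O)$, because the closures of $T_\alpha$ and $S_\beta$ in
$\Sigma\times\Sigma$ meet only in
$(\alpha\cap\beta_1)\times(\alpha\cap\beta_2)\subset C$. By
Lemma~\ref{lem:vanish}(i), applied to $O$ and to $D$, the pentagon represents the
image of $[\alpha]$ in $H_2(\oC,\varpi^{-1}(O);R)$. It meets $S_\beta$ transversely,
and the formula follows.
\end{proof}

We denote this sum by $\langle\alpha,\beta\rangle$. It is an element of $\Z[Q]$. For
two points $z,z'$ of $T_\alpha\cap S_\beta$, let $\omega(z,z')$ be a loop that goes
from $z$ to $z'$ in $T_\alpha$ and returns in $S_\beta$. With the usual conventions,
\begin{equation}\label{eq:ratio}
m(z)^{-1}m(z')\ \text{ is conjugate to }\ \Phi(\omega(z,z')).
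\end{equation}

\section{The intersection pairing and faithfulness}\label{sec:pairing}

Recall that $\alpha$ and $\beta$ are in \emph{minimal position} if they are transverse
and no isotopy relative to $X$ reduces the number of their intersection points. In
that case, no subarc of $\alpha$ joining two distinct points of $\alpha\cap\beta$ is
homotopic in $\Sigma\setminus X$, with fixed endpoints, to a subarc of $\beta$,
see~\cite[Section~1.2]{FM}. Most of this section is occupied by the proof of the
following result.

\begin{prop}\label{prop:key}
Let $\alpha$ and $\beta$ be arcs in minimal position with no common endpoint, and
suppose that $\alpha\cap\beta\neq\varnothing$. Then
$\langle\alpha,\beta\rangle\neq0$ in $\Z[Q]$ for at least one of the two ways of
numbering $\beta_1$ and $\beta_2$.
\end{prop}

\subsection{Extremal lifts}

Let $\tS$ be the universal covering of $\Sigma$, let $\widetilde X$ be the preimage of
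$X$, and fix lifts $\ta$ and $\tb$ of the two arcs. Distinct translates of $\ta$ are
disjoint, and so are distinct translates of $\tb$.

The group $\pi$ has a total ordering that is invariant under multiplication on both
sides~\cite{RW}. The set of $\gamma\in\pi$ for which $\gamma\tb$ meets $\ta$ is finite
and non-empty. Replacing $\tb$ by a translate, we may assume that its greatest element
is $1$. Then $\ta$ meets $\tb$, and
\begin{equation}\label{eq:extremal}
\text{for every }\gamma\neq1,\qquad
\ta\cap\gamma\tb=\varnothing\quad\text{or}\quad\gamma\ta\cap\tb=\varnothing.
\end{equation}
In other words, $1$ is an extreme point of this set in the sense of
Bowditch~\cite{Bow}.

Identify $\tS$ with $\C$ by an orientation-preserving diffeomorphism in such a way
that $\tb$ is a horizontal segment, and $\ta$ is vertical near its intersections with
$\tb$. We number the parallel arcs so that the lift $\tb_1$ lies below $\tb$, and
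$\tb_2$ lies above it. Rotating the picture by a half-turn exchanges the two
numberings.

Let $p_i=\ta(s_i)$, where $s_1<\cdots<s_r$, be the points of $\ta\cap\tb$. Set
$\epsilon_i=1$ if $\ta$ crosses upwards at $p_i$, and $\epsilon_i=-1$ otherwise. Let
$\ell_{ij}$ be the loop that goes from $p_i$ to $p_j$ along $\ta$ and returns along
$\tb$. By~\eqref{eq:extremal}, a point $\gamma p_1$ with $\gamma\neq1$ does not lie on
$\ta\cup\tb$. We may therefore define integers by the following finite sums of winding
numbers:
\[
a_i=\sum_{x\in\widetilde X}\wind(\ell_{1i},x),\qquad
e_i=\sum_{\gamma\neq1}\wind(\ell_{1i},\gamma p_1).
\]
Note that $\wind(\ell_{ij},\cdot)=\wind(\ell_{1j},\cdot)-\wind(\ell_{1i},\cdot)$.

We measure angles in full turns. Let $\theta(s,s')$ be a continuous determination of
the argument of $\ta(s')-\ta(s)$ for $s<s'$, extended to $s=s'$ by the direction of
the tangent vector. Put $\theta_{ij}=\theta_{ji}=\theta(s_i,s_j)$ for $i\leq j$. Then
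\begin{equation}\label{eq:angles}
\theta_{ii}\in\tfrac14\epsilon_i+\Z,\qquad\text{and}\qquad
\theta_{ij}\in\tfrac12\Z\ \text{ if }i\neq j.
\end{equation}

\subsection{The terms associated with an extremal lift}

Lift each point of $T_\alpha\cap S_\beta$ to $\ta\times\ta$, and consider those whose
lift lies in $\tb_1\times\tb_2$. They are indexed by
\[
J=\{(i,j): i<j\}\cup\{(i,i):\epsilon_i=1\},
\]
where the point $z_{ij}$ has its first coordinate near $p_i$ and its second near
$p_j$. Up to a common factor $\pm1$, its sign is $\epsilon_i\epsilon_j$.

By~\eqref{eq:ratio}, $m(z)$ and $m(z')$ have the same image in $\pi\times\pi$ if and
only if $\omega(z,z')$ lifts to a closed loop in $\tS\times\tS$. So the elements
$m(z_{ij})$ have a common image in $\pi\times\pi$, and no other term of
$\langle\alpha,\beta\rangle$ has this image. It is thus enough to prove that the terms
indexed by $J$ have a non-zero sum.

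Let $(\widetilde y_1,\widetilde y_2)$ be the closed lift of
$\omega(z_{ij},z_{i'j'})$. As $\tS\times\tS$ is simply connected, this loop is a
product of meridians, and inverses of meridians, of the lifted divisors. Its image
under $\Phi$ is therefore given by its linking numbers with these divisors:
\begin{equation}\label{eq:link}
\Phi(\omega(z_{ij},z_{i'j'}))=q^{a_{i'}+a_{j'}-a_i-a_j}\;t^{\sum_{\gamma\in\pi}W_\gamma},
\qquad W_\gamma=\wind(\widetilde y_2-\gamma\widetilde y_1,0).
\end{equation}

\begin{lem}\label{lem:translates}
We have $\sum_{\gamma\neq1}W_\gamma=e_{i'}+e_{j'}-e_i-e_j$.
\end{lem}

\begin{proof}
Fix $\gamma\neq1$, and consider the loop
$(u,v)=(\widetilde y_2,\gamma\widetilde y_1)$ in $\FF_2(\C)$. Collapsing $\beta_1$ and
$\beta_2$ onto $\beta$ is a homotopy of this loop in $\FF_2(\C)$. The loop then goes
from $(p_j,\gamma p_i)$ to $(p_{j'},\gamma p_{i'})$ in the square
$\ta\times\gamma\ta$, and returns in the square $\tb\times\gamma\tb$. Both squares are
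contained in $\FF_2(\C)$, so within each of them we may move $u$ and $v$ one at a
time, in either order.

Suppose first that $\ta\cap\gamma\tb=\varnothing$. Perform the four moves in the
following order: $v$ along $\gamma\ta$, then $u$ along $\ta$, then $v$ along
$\gamma\tb$, then $u$ along $\tb$. The two middle moves take place in the square
$\ta\times\gamma\tb$, which also lies in $\FF_2(\C)$, so they may be exchanged. Now
$v$ describes $\gamma\ell_{ii'}$ while $u=p_j$, after which $u$ describes $\ell_{jj'}$
while $v=\gamma p_i$. Hence
\[
W_\gamma=\wind(\gamma\ell_{ii'},p_j)+\wind(\ell_{jj'},\gamma p_i).
\]
The loop $\gamma\ell_{ii'}$ misses $\ta$, which contains $p_j$ and $p_1$. The loop
$\ell_{jj'}$ misses $\gamma\tb$, which contains $\gamma p_i$ and $\gamma p_1$.
Therefore
\begin{equation}\label{eq:split}
W_\gamma=\wind(\ell_{ii'},\gamma^{-1}p_1)+\wind(\ell_{jj'},\gamma p_1).
\end{equation}

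In the remaining case, $\gamma\ta\cap\tb=\varnothing$ by~\eqref{eq:extremal}. We move
$u$ before $v$ in both squares, and exchange the middle moves inside
$\tb\times\gamma\ta$. Since $\gamma\ell_{ii'}$ misses $\tb$ and $\ell_{jj'}$ misses
$\gamma\ta$, we again obtain~\eqref{eq:split}. Summing over $\gamma\neq1$ proves the
lemma.
\end{proof}

It remains to compute $W_1$. Along $T_\alpha$, the argument of
$\widetilde y_2-\widetilde y_1$ is given by $\theta$. Along $S_\beta$, this vector
stays in the open upper half-plane. When $z_{ij}$ is slid to $(p_i,p_j)$, its
direction stays in the closed upper half-plane, so the integer part of $\theta$ does
not change. Thus $W_1=\lfloor\theta_{i'j'}\rfloor-\lfloor\theta_{ij}\rfloor$. Together
with \eqref{eq:ratio}, \eqref{eq:link} and Lemma~\ref{lem:translates}, this shows that
the sum of the terms indexed by $J$ is a unit times the Laurent polynomial
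\begin{equation}\label{eq:poly}
P(q,t)=\sum_{(i,j)\in J}\epsilon_i\epsilon_j\;q^{a_i+a_j}\;
t^{e_i+e_j+\lfloor\theta_{ij}\rfloor}.
\end{equation}

\subsection{The leading coefficient}

The next lemma is the geometric core of the Key Lemma of~\cite{Big}. We repeat
Bigelow's argument in our notation.

\begin{lem}\label{lem:bigelow}
If $a_i=\max_k a_k$, then $\theta_{ij}\leq\theta_{ii}-\frac14$ for all $j\neq i$.
\end{lem}

\begin{proof}
Reversing $\alpha$ adds $\frac12$ to all of the angles and preserves the differences
$a_k-a_i$, so we may assume that $j>i$. By~\eqref{eq:angles}, it suffices to rule out
the inequality $\theta_{ij}>\theta_{ii}$. Suppose that it holds.

Take polar coordinates centred at $p_i$, with radius and angle ranging over the
half-plane $[0,\infty)\times\R$. The path $\ta|_{[s_i,s_j]}$ lifts to an embedded path
$s\mapsto(|\ta(s)-p_i|,\theta(s_i,s))$ that meets the boundary only at its origin
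$(0,\theta_{ii})$. The segment of $\tb$ from $p_i$ to $p_j$ lifts to a radial segment
at angle $\theta_{ij}$. Let $s_k$ be the first time at which the lifted path meets
this radial segment.

Follow the lifted path up to time $s_k$, then the radial segment to
$(0,\theta_{ij})$, and then the boundary down to $(0,\theta_{ii})$. This is a Jordan
curve, and it is positively oriented because $\theta_{ij}>\theta_{ii}$. It projects to
$\ell_{ik}$. Hence $a_k-a_i$ is the number of preimages of points of $\widetilde X$ in
the disc that it bounds. As $a_i$ is maximal, there are none. So $\ell_{ik}$ is
null-homotopic in $\tS\setminus\widetilde X$, which contradicts minimal position.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $I$ be the set of indices $i$ for which $a_i$ is maximal. Put
$\mu_i=2e_i+\theta_{ii}$, and choose $k\in I$ such that $\mu_k=\max_{i\in I}\mu_i$. A
half-turn of the picture adds the same constant to every $\mu_i$ and changes the sign
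of every $\epsilon_i$. We may therefore number the parallel arcs so that
$\epsilon_k=1$. Then $(k,k)\in J$, and the terms of~\eqref{eq:poly} of highest degree
in $q$ are those for which $i,j\in I$.

For such a term,
$\lfloor\theta_{ij}\rfloor\leq\min(\theta_{ii},\theta_{jj})-\frac14$. This follows
from Lemma~\ref{lem:bigelow} if $i<j$, and from~\eqref{eq:angles} if $i=j$. Its degree
in $t$ therefore satisfies
\[
e_i+e_j+\lfloor\theta_{ij}\rfloor\ \leq\ \tfrac12(\mu_i+\mu_j)-\tfrac14\ \leq\
\mu_k-\tfrac14.
\]
The term $(k,k)$ attains this bound. If $(i,j)$ attains it, then $\mu_i=\mu_j=\mu_k$,
so $\epsilon_i=\epsilon_j=1$ by~\eqref{eq:angles}. The coefficient of
$q^{2a_k}t^{\mu_k-1/4}$ in $P(q,t)$ is thus positive, and
$\langle\alpha,\beta\rangle\neq0$.
\end{proof}

\subsection{Faithfulness}

\begin{thm}\label{thm:adm}
For every admissible ring $R$, the group $P_n(\Sigma)$ acts faithfully on $H_2(C;R)$.
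\end{thm}

\begin{proof}
Suppose that $\varphi\in P_n(\Sigma)$ acts trivially. Extend the motion of the strings
to an isotopy of $\Sigma$, and let $f$ be the resulting diffeomorphism, which fixes
$X$ pointwise. The action of $\varphi$ is induced by a lift of $f\times f$. So for
every arc $\alpha$, the classes $[f(\alpha)]$ and $[\alpha]$ agree up to a unit.

Let $\beta$ be an arc disjoint from $\alpha$, endpoints included. Isotope $f$ relative
to $X$ so that $f(\alpha)$ and $\beta$ are in minimal position. For both numberings of
the parallel arcs, $\iota_\beta([\alpha])=0$, and hence
$\langle f(\alpha),\beta\rangle=0$ by Lemma~\ref{lem:pairing}. Since $\Z[Q]\subset R$,
Proposition~\ref{prop:key} shows that $f(\alpha)$ is disjoint from $\beta$.

At least two points of $X$ are not endpoints of $\alpha$. Choose a cell decomposition
of $\Sigma$ whose vertices are all such points, whose edges are arcs, and for which
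$\alpha$ lies in the interior of a face. Replace the edges and $f(\alpha)$ by
geodesics for a complete hyperbolic metric of finite area on $\Sigma\setminus X$. Then
$f(\alpha)$ misses all of the edges simultaneously, so it lies in the same face as
$\alpha$. This face is a disc containing just two points of $X$, so $f(\alpha)$ is
isotopic to $\alpha$.

Thus $f$ preserves the isotopy class of every arc and fixes $X$ pointwise. By the
Alexander method~\cite[Section~2.3]{FM}, $f$ is isotopic to the identity relative to
$X$. For $g\geq2$, the homomorphism from $P_n(\Sigma)$ to the mapping class group of
$(\Sigma,X)$ is injective~\cite[Theorem~4.2]{Bir}, so $\varphi=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
A braid that acts trivially on $H_2(C;\Z[Q])$ also acts trivially on its localisation
$H_2(C;\Z[Q][\delta^{-1}])$. Theorem~\ref{thm:adm} then applies.
\end{proof}

\section{The group ring of a surface group}\label{sec:rings}

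We now eliminate the two factors $\pi$ of $Q$. Let $\cA=\Z\langle a,b\rangle$ be the
free associative algebra on two generators. Tensor products are taken over $\Z$.

\begin{prop}\label{prop:embed}
There is an injective ring homomorphism $\Z[\pi]\to M_d(\cA^{\otimes5})$, where
$d=5^5$.
\end{prop}

\begin{proof}
Let $W$ be the Coxeter group generated by the set $S$ of reflections in the sides of a
right-angled hyperbolic pentagon. It contains the fundamental group of the closed
non-orientable surface of Euler characteristic $-1$, see~\cite{Sco}, and so it
contains $\pi$. It suffices to embed $\Z[W]$. We do so by deforming the geometric
representation of $W$.

Let $(\mathbf e_s)_{s\in S}$ be the standard basis of column vectors, and let
$(\mathbf e_s^*)$ be the dual basis. Put $\lambda_s=2\sum\mathbf e_{s'}^*$, where the
sum is over the generators $s'$ that do not commute with $s$. Fix one of the five
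non-commuting pairs $\{u,v\}\subset S$. Set $c_u=a$, $c_v=b$, and $c_s=1$ for the
other generators, and define
\[
\rho_{uv}(s)=1+\mathbf e_s\,(c_s\lambda_s-2\mathbf e_s^*)\in M_5(\cA).
\]
The row vector in brackets takes the value $-2$ on $\mathbf e_s$, and vanishes on
$\mathbf e_{s'}$ if $s'\neq s$ commutes with $s$. So the defining relations of $W$
hold, and $\rho_{uv}$ is a representation. On the subgroup $W'$ generated by
$S\setminus\{u,v\}$, it agrees with the geometric representation.

Choose a reduced word for $w\in W$. Let $\nu_{uv}(w)$ be the monomial of $\cA$
obtained from it by replacing each letter $s$ by $c_s$. Then
\[
\rho_{uv}(w)=N_{uv}(w)\,\nu_{uv}(w)+\text{terms of lower degree}.
\]
Here $N_{uv}(w)$ is the integer matrix obtained from the word by replacing each letter
$s\in\{u,v\}$ by $\mathbf e_s\lambda_s$, and every other letter by its geometric
matrix.

We claim that $N_{uv}(w)\neq0$. The matrices $\mathbf e_s\lambda_s$ have rank one and
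the other factors are invertible. So it is enough to check that
$\lambda_s(z\mathbf e_{s'})\neq0$ for each subword $szs'$ with $s,s'\in\{u,v\}$ and
$z\in W'$. The coefficients of a root all have the same sign, and its support is
connected in the Coxeter graph (see~\cite[Chapter~4]{BB} for root systems). The root
$z\mathbf e_{s'}$ has coefficient $1$ on $\mathbf e_{s'}$, so it is positive. If
$s\neq s'$, it follows that $\lambda_s(z\mathbf e_{s'})\geq2$. If $s=s'$ and
$\lambda_s(z\mathbf e_s)=0$, then the support contains no neighbour of $s$, so
$z\mathbf e_s=\mathbf e_s$. But then $z$ commutes with $s$, and $szs$ is not reduced.
This proves the claim.

Let $\rho$ be the tensor product of the five representations $\rho_{uv}$. The part of
$\rho(w)$ of highest total degree is a non-zero integer matrix times the monomial
$\nu(w)=\bigotimes\nu_{uv}(w)$. This monomial determines $w$. Indeed, suppose that two
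words have the same subword on each non-commuting pair. The first letter of one of
them occurs in the other, and commutes with all of the letters that precede its first
occurrence there. By induction on length, the two words represent the same element.

Finally, given a non-zero element of $\Z[W]$, choose $w$ in its support with $\nu(w)$
of maximal degree. No other element of the support contributes to the coefficient of
$\nu(w)$ in the image under $\rho$. This image is therefore non-zero.
\end{proof}

Set $\cR=\cA^{\otimes10}\otimes\Z[H]$. This is a free $\Z[q^{\pm1},t^{\pm1}]$-module,
so it is a subring of $\cR[\delta^{-1}]$. Since all of the rings involved are free
$\Z$-modules, Proposition~\ref{prop:embed} gives an embedding
\[
\Z[Q]=\Z[\pi]\otimes\Z[\pi]\otimes\Z[H]\longrightarrow M_{d^2}(\cR).
\]
In particular, \emph{the ring $M_{d^2}(\cR[\delta^{-1}])$ is admissible}.

\begin{lem}\label{lem:rings}\mbox{}
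\begin{enumerate}[(i)]
\item There is a torsion-free polycyclic metabelian group $G$, having $H$ as a direct
factor, such that the inclusion $\Z[H]\subset\Z[G]$ extends to an embedding of $\cR$.
\item The ring $\cR[\delta^{-1}]$ embeds in the skew field of fractions $\cD$ of the
rational group algebra of a finitely-generated torsion-free nilpotent group of class
two.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\eta=2+\sqrt3$, and let $\Lambda\cong\Z^2\rtimes\Z$ be the group of affine
maps $x\mapsto\eta^kx+c$, where $k\in\Z$ and $c\in\Z[\sqrt3]$. A positive word of
length $k$ in the two maps $x\mapsto\eta x$ and $x\mapsto\eta x+1$ has the form
$x\mapsto\eta^kx+\sum_{i<k}d_i\eta^i$, where the digits $d_i\in\{0,1\}$ record its
letters. As $\eta>2$, distinct words give distinct maps. Hence $\cA$ embeds in
$\Z[\Lambda]$, and we take $G=\Lambda^{10}\times H$.

(ii) Let $U$ be the group of upper unitriangular $3\times3$ integer matrices. By a
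theorem of Makar-Limanov~\cite{ML}, the skew field of fractions $\cD_0$ of $\Q[U]$
contains a free $\Q$-algebra on two generators. So $\cR$ embeds in
$\cD_0^{\otimes10}\otimes\Q[H]$. This ring is an Ore localisation of the Noetherian
domain $\Q[U^{10}\times H]$, and is therefore contained in the skew field of fractions
$\cD$ of that domain. The element $\delta$ is non-zero, so it is invertible in $\cD$.
\end{proof}

\section{Matrix representations of surface braid groups}\label{sec:matrices}

In this section $\Sigma$ is an arbitrary compact, connected surface. The ring $\cR$
will be that of Section~\ref{sec:rings}, formed for a suitable closed surface
$\Sigma'$ of genus $g\geq2$ and a suitable number $m\geq4$ of strings.

\begin{prop}\label{prop:matrices}
Let $n\geq1$. For suitable $\Sigma'$, $m$ and $N$, the group $B_n(\Sigma)$ embeds in
$\GL_N(\cR[\delta^{-1}])$. If $\Sigma$ has non-empty boundary, it embeds in
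$\GL_N(\cR)$.
\end{prop}

\begin{proof}
A $k$-fold covering $\Sigma_1\to\Sigma$ induces an embedding
$B_n(\Sigma)\to B_{kn}(\Sigma_1)$, see~\cite{GG}. We may therefore assume that
$\Sigma$ is orientable, and that $n\geq4$ if $\Sigma$ is closed of genus at least two.
Inducing from a subgroup of finite index preserves faithfulness and freeness, so it
suffices to treat $P_n(\Sigma)$. There are three cases.

\medskip
\noindent\emph{Closed surfaces of genus at least two.} Take $\Sigma'=\Sigma$, $m=n$
and $R=M_{d^2}(\cR[\delta^{-1}])$. Let $P_n(\Sigma)$ act trivially on the summand
$R^k$ of Lemma~\ref{lem:vanish}(ii). By Theorem~\ref{thm:adm}, we obtain a faithful
action on a free $R$-module of finite rank, as required.

\medskip
\noindent\emph{Surfaces with boundary.} Glue a one-holed surface of genus two to each
boundary component of $\Sigma$ to obtain $\Sigma'$. Let $m=\max(4,n+1)$, and let
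$\Sigma^\circ$ be the complement in $\Sigma'$ of a point lying outside $\Sigma$. No
component of $\Sigma'\setminus\Sigma$ is a disc, so adding trivial strings embeds
$P_n(\Sigma)$ in $P_m(\Sigma')$, see~\cite[Theorem~2.3]{PR}. The image lies in the
subgroup $P_{m-1}(\Sigma^\circ)$, and we shall embed the latter group.

Put $R_0=M_{d^2}(\cR)$, and let $C$ be the configuration space associated with
$\Sigma'$ and $m$. The group $P_{m-1}(\Sigma^\circ)$ acts faithfully on $H_2(C;R_0)$,
since by Theorem~\ref{thm:adm} it does so after $\delta$ is inverted. We enlarge this
module to a free one by the Long--Moody construction~\cite{Lon}.

Let $F$ be a free normal subgroup of finite rank $r$ of a group $\Gamma$, let $I_F$ be
its augmentation ideal, and let $V$ be a $(\Z[\Gamma],R_0)$-bimodule. Then $\Gamma$
acts on
\[
\mathcal L_F(V)=I_F\otimes_{\Z[F]}V\qquad\text{by}\qquad
\gamma(x\otimes v)=\gamma x\gamma^{-1}\otimes\gamma v.
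\]
As $I_F$ is a free $\Z[F]$-module of rank $r$, the functor $\mathcal L_F$ is exact,
and $\mathcal L_F(V)\cong V^r$ as an $R_0$-module. The kernel of the multiplication
map $\mathcal L_F(V)\to V$ is $H_1(F;V)$, with its natural action of $\Gamma/F$.

Consider the two Fadell--Neuwirth sequences
\begin{gather*}
1\to F_2\to P_{m+1}(\Sigma^\circ)\to P_m(\Sigma^\circ)\to1,\\
1\to F_1\to P_m(\Sigma^\circ)\to P_{m-1}(\Sigma^\circ)\to1.
\end{gather*}
The kernels $F_1$ and $F_2$ are free of finite rank. Both sequences split, by adding a
point near the puncture. By the Hochschild--Serre spectral sequence,
$H_2(C;R_0)=H_1(F_1;H_1(F_2;R_0))$. Restricting along the section at each of the two
stages, we obtain equivariant inclusions
\[
H_2(C;R_0)\subset\mathcal L_{F_1}(H_1(F_2;R_0))\subset
\mathcal L_{F_1}(\mathcal L_{F_2}(R_0)).
\]
The last module is free of finite rank over $R_0$, and $P_{m-1}(\Sigma^\circ)$ acts on
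it faithfully.

\medskip
\noindent\emph{The torus and the sphere.} Translating the first point to the origin
shows that the pure braid group of the torus is the product of $\Z^2$ and a pure braid
group of the one-holed torus. For $n\geq3$, normalising three points by a M\"obius
transformation shows that $P_n(S^2)$ is the product of $\Z/2\Z$ and a pure braid group
of the three-holed sphere. For $n\leq2$, the group $P_n(S^2)$ is trivial. As $\Z^2$
and $\Z/2\Z$ are linear over $\Z$, the previous case applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts~(i) and~(ii) follow from Proposition~\ref{prop:matrices} and
Lemma~\ref{lem:rings}(i). Part~(iii) follows from the same proposition and
Lemma~\ref{lem:rings}(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:balls}]
Use the representation of Proposition~\ref{prop:matrices}, and fix a word metric on
$H$. There is an integer $c$, independent of $L$, with the following property. If two
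braids have length at most $L$, then each entry of the difference of their matrices is
of the form $\delta^{-cL}\xi$, where $\xi\in\cR$ has degree at most $cL$ in each
factor $\cA$, and $\delta\xi$ involves only elements of $H$ of length at most
$c^2L$. We shall construct a representation of $\cR[\delta^{-1}]$, of dimension
polynomial in $L$, in which no such element $\xi\neq0$ vanishes.

Represent each of the ten factors $\cA$ by matrices of size $cL+1$, sending $a$ and
$b$ to matrices supported on the superdiagonal. Choose all of the entries that occur
to be algebraically independent complex numbers. For a word of length $k\leq cL$, the
$(1,k+1)$ entry of its image is a monomial in these numbers that determines the word.

Next, $H$ embeds in a group of unitriangular integer matrices, in which the entries of
an element grow polynomially with its length. Reducing modulo a suitable integer, we
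obtain a finite quotient $\overline H$ of order polynomial in $L$ into which the ball
of radius $c^2L$ injects. The algebra $\Q[\overline H]$ is semisimple and $\delta$ is
central, so $\delta$ acts invertibly on the ideal $\delta\,\Q[\overline H]$. We let
$\Z[H][\delta^{-1}]$ act on this ideal.

Take the tensor product of these eleven representations. Write $\xi\neq0$ as a
combination of monomials of $\cA^{\otimes10}$ with coefficients in $\Z[H]$, and let
$\zeta$ be a non-zero coefficient. Then $\zeta\delta$ is non-zero in
$\Q[\overline H]$, so $\zeta$ acts by a non-zero rational matrix. By algebraic
independence, $\xi$ has non-zero image.
\end{proof}

\end{document}
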